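\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\Hod}{H_{\mathrm{od}}}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\slim}{s-lim}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
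\newtheorem{prop}[theorem]{Proposition}

\begin{document}
\title{\bf Asymptotic Completeness for the BFSS Matrix Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Scattering theory is developed for the supersymmetric quantum mechanics of
$N\times N$ matrices that describes $N$ D0-branes, or a regularized
supermembrane (the {\it BFSS model}). For every $N$ and at all energies, the
channel wave operators are shown to exist and to be {\it asymptotically
complete}: every state is a superposition of states that break up into freely
moving bound states of smaller matrix models. Hence the scattering matrix is
unitary and the Hamiltonian has no singular continuous spectrum. Nothing is
assumed about the bound states. The proof combines a decoupling estimate for two
distant, non-commuting blocks with a positive commutator estimate and with the
positivity of an asymptotic observable.

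The results also hold for the models with four and eight supercharges. Our
estimates are not uniform in $N$.
\end{abstract}

\section{Introduction}

Reducing supersymmetric Yang--Mills theory to zero space dimensions yields a
Schr\"odinger operator whose variables are $N\times N$ matrices \cite{CH}. The
same operator regularizes the supermembrane \cite{dWHN}. Banks, Fischler, Shenker
and Susskind \cite{BFSS} proposed that its {\it scattering matrix} converges, as
$N\to\infty$, to that of eleven-dimensional M-theory, and Susskind \cite{Su} gave
a version of this conjecture for finite $N$. Both conjectures presuppose that the
model has a unitary scattering matrix, acting on states of freely moving bound
clusters.

Without fermions the spectrum of the model is discrete \cite{Si}. With fermions
it is the half-line $[0,\infty)$, as was proven by de Wit, L\"uscher and Nicolai
\cite{dWLN} by means of trial states. Much of the later work concerns states of
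zero energy. They have been approached through index theory \cite{Yi,SeS,MNS} and
through Born--Oppenheimer expansions at large distances
\cite{HaS,Ko,FGHHY,HH,LY}. Scattering states were constructed formally in
\cite{PW}, and amplitudes have been studied by the methods of theoretical
physics; see, e.g., \cite{BBPT,HM}. These works do not control the evolution of a
general state over infinite times. The theorems on $N$-body Schr\"odinger operators
\cite{SiS,Gr,Ya} do not apply either, because the potential is a quartic
polynomial. The forces between distant clusters decay only because two large
zero-point energies cancel.

This leaves the following problems, of which we know no earlier solution:
\begin{enumerate}
\item[i)] to construct the wave operators;
\item[ii)] to determine the nature of the continuous spectrum;
\item[iii)] to prove {\it asymptotic completeness}, and with it the unitarity of
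the scattering matrix.
\end{enumerate}
This paper solves all three, for every $N$.

Let us describe the result. The variables are $X_1,\dots,X_d\in\mathfrak{su}(N)$,
with $d=9$ in the BFSS model. The Hamiltonian
\begin{equation}\label{eq:H}
H=-\Delta+V(X)+H_F(X),\qquad V(X)=\sum_{s<s'}\big|[X_s,X_{s'}]\big|^2,
\end{equation}
acts on a space $\cH_N$ of gauge invariant, spinor valued wave functions. The
matrix $H_F(X)$ is linear in $X$. A state can escape to infinity if the matrices
become nearly block diagonal, with blocks of sizes $\bn=(n_1,\dots,n_q)$ whose
centers move apart. The off-diagonal entries then oscillate rapidly. We {\it
dress} the blocks by putting these entries into their ground state. This defines
an identification operator $I_\bn$, and the wave operators are
\[
\Omega^\pm_\bn=\slim_{t\to\pm\infty}e^{\ri tH}I_\bn e^{-\ri tH_\bn}P_\bn .
\]
Here $H_\bn$ is the Hamiltonian of the decoupled blocks, and $P_\bn$ projects
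each block onto its bound states. Our {\it main result}, Theorem~\ref{thm:main},
says that these limits exist and that
\begin{equation}\label{eq:AC}
\cH_N=\bigoplus_{\bn}\Ran\Omega^+_\bn=\bigoplus_{\bn}\Ran\Omega^-_\bn .
\end{equation}
The term $\bn=(N)$ is the space of bound states of $H$. We do not determine the
bound states, and we use no information on their number, energies or decay.

The strategy is the one by which Fr\"ohlich, Griesemer and Schlein \cite{FGS},
building on \cite{DG}, proved asymptotic completeness for Rayleigh scattering at
a freely moving atom. One constructs an {\it asymptotic observable} $W$ that
detects escape to infinity and that factors through an inverse wave operator. A
positive commutator estimate shows that $W$ is {\it positive} on the orthogonal
complement of the bound states. An induction, here on $N$, completes the
proof. To build $W$ we use convex functions in the manner of Yafaev \cite{Ya} and
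of Hunziker and Sigal \cite{HuS}. The commutator estimate is obtained by the
induction familiar from Mourre theory \cite{Mo,FH}. Our gauge is a block version
of the one in \cite{dWLN}.

Three new ingredients make this strategy work for matrices. First, the interaction
between two dressed blocks is of short range even if the matrices within a block
do not commute and are as large as the distance between the blocks. Second, the
sum of the $k$ largest eigenvalues of one matrix moves almost freely whenever
these eigenvalues are well separated from the others. These sums replace the
particle coordinates, so the matrices need never be diagonalized simultaneously.
Third, rotation invariance implies that a single matrix detects every escaping
state.

Section~\ref{sec:model} defines the model. In Section~\ref{sec:spec} we construct
the dressed states, prove the decoupling estimate, and derive the positive
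commutator estimate. Section~\ref{sec:scatt} contains the statement of the main
theorem, the construction of the asymptotic observable, the proof of its
positivity, and the induction. Two appendices collect general estimates.

\section{The Model}\label{sec:model}

Let $d\in\{3,5,9\}$. Indices $s,s'$ run from $1$ to $d$, and indices $i,j$ from
$1$ to $d-1$. Let $\gamma^s$ be real symmetric matrices of size $2(d-1)$ with
$\{\gamma^s,\gamma^{s'}\}=2\delta_{ss'}$. Products of one, of two distinct, or of
three of them have trace zero. For a Euclidean space $\mathfrak v$, let
$\F(\mathfrak v)$ be the irreducible module for self-adjoint generators
$\theta(\xi)$, $\xi\in\mathfrak v\otimes\R^{2(d-1)}$, with
$\{\theta(\xi),\theta(\xi')\}=\sprod{\xi}{\xi'}$. Direct sums of spaces correspond
to graded tensor products of modules.

We equip $\fg=\mathfrak{su}(N)$ with the scalar product $-\Tr AB$. The group
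$SU(N)$ acts on $\F(\fg)$ by the spin representation $\rho$. The Hilbert space
consists of the {\it singlets},
\[
\cH_N=\{\Psi\in L^2(\fg^d;\F(\fg)):\ \Psi(UXU^{-1})=\rho(U)\Psi(X),\ U\in SU(N)\}.
\]
The Hamiltonian $H=H_N$ is given by \eqref{eq:H}, with
\[
H_F(X)=\ri\sum_a\theta(e_a)\theta(K(X)e_a),\qquad K(X)=\sum_s\ad X_s\otimes\gamma^s,
\]
where $(e_a)$ is an orthonormal basis. The lowest eigenvalue of $H_F(X)$ is
$-\frac12\Tr|K(X)|$. For $N=1$ we have $\cH_1=\C$ and $H_1=0$. We use three known
facts.
\begin{quote}
{\bf (F1)} On smooth, compactly supported singlets, $H$ is the square of a
symmetric supercharge. In particular $H\geq0$ \cite{dWHN,dWLN,FGHHY}.

{\bf (F2)} $H$ is essentially self-adjoint on this domain, and $\cos(\tau\sqrt H)$
enlarges supports by a distance of at most $|\tau|$ \cite{Ch}.

{\bf (F3)} $H$ commutes with a strongly continuous unitary representation of
$\mathrm{Spin}(d)$ that rotates the index $s$ of $X_s$ \cite{FGHHY}.
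\end{quote}
We write $a\lesssim b$ for $a\leq Cb$. Constants may depend on $N$ and on fixed
cutoff parameters, but never on the state, the scale $r\geq 1$ or the time $t$.

\medskip\noindent{\it Eigenvalue sums.}
Let $\lambda_1\geq\dots\geq\lambda_N$ be the eigenvalues of $-\ri X_s$. For
$\nu=(k,s)$ with $1\leq k<N$, put
\[
\sigma_\nu(X)=\frac{\lambda_1+\dots+\lambda_k}{k(N-k)},\qquad
\gap_\nu(X)=\lambda_k-\lambda_{k+1},\qquad m_s=\max_k\sigma_{k,s}.
\]
These are gauge invariant Lipschitz functions, and $m_s$ is comparable to
$|X_s|$. Writing the gap as a second difference of partial sums gives
$\gap_{k,s}\geq 2m_s-2k(N-k)(m_s-\sigma_{k,s})$. With $\vartheta_0=1-2/N^2$, it
follows that
\begin{equation}\label{eq:gap}
\sigma_{k,s}\geq\vartheta_0m_s\quad\Longrightarrow\quad\gap_{k,s}\geq m_s .
\end{equation}

\medskip\noindent{\it Blocks.}
Let $\bn=(n_1,\dots,n_q)$ be an ordered tuple of positive integers with sum $N$.
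Let $L\subset SU(N)$ be the group of block diagonal matrices of this shape. Its
Lie algebra is $\fl=\fz\oplus\bigoplus_a\mathfrak{su}(n_a)$, with center $\fz$.
We put $\fm=\fl^\perp$, and we denote the component of $Z\in\fl^d$ in $\fz^d$ by
$z$. Let $H_\fl$ be the differential expression \eqref{eq:H} for the algebra
$\fl$. On $L$-singlets it defines the operator
\[
H_\bn=p^2+\sum_aH_{n_a}\quad\text{on}\quad
\cH_\bn=L^2(\fz^d;\F(\fz))\otimes\bigotimes_a\cH_{n_a},\qquad p=-\ri\nabla_z .
\]
It is non-negative and has property (F2). Functions on $\fg^d$ act on $\cH_\bn$
by restriction to $\fl^d$.

We identify $\fm$ with the complex space of strictly upper block triangular
matrices. For $Z\in\fl^d$, the maps $D_s=\ad Z_s|_\fm$ are complex linear and
antisymmetric. Let $\gap(Z)$ be the lowest eigenvalue of $-\ri D_d$. It is
positive if and only if the spectrum of each block of $-\ri Z_d$ lies strictly
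above that of the next block. We define the slice
\[
\Sigma_\bn=\{Z+y:\ Z\in\fl^d,\ \gap(Z)>0,\ y\in\fm^d,\ y_d=0\}.
\]
If $\gap_{k,d}(X)>0$ at all the cuts $k=n_1+\dots+n_a$, $a<q$, then $X$ is
conjugate to a point of $\Sigma_\bn$, which is unique up to $L$. The Jacobian is
$\delta=|\det_\R D_d|$. Hence $\Psi\mapsto\mathrm{const}\cdot\delta^{1/2}\Psi|_{\Sigma_\bn}$
maps the singlets supported on such $X$ unitarily onto the $L$-equivariant
functions in $L^2(\Sigma_\bn;\F(\fl)\otimes\F(\fm))$. We identify these two spaces.

For $\gap(Z)>0$ we introduce $M=(-\sum_sD_s^2)^{1/2}\geq\gap(Z)$ and the following
symmetric operators on $\fm^{d-1}$, on which $M$ acts componentwise:
\[
\sG_{ij}=\delta_{ij}+D_iD_d^{-2}D_j,\qquad
\sV_{ij}=M^2\delta_{ij}+D_iD_j-2[D_i,D_j],\qquad
\sV_0=\sG^{-1/2}M^2\sG^{-1/2}.
\]
Note that $\sG\geq1$. We realize $\F(\fm)$ as the fermionic Fock space over
$\fm\otimes_\C\C^{2(d-1)}$. The part of $H_F(Z)$ that acts on it is the second
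quantization $2\,\rd\Gamma(\sK)$ of the traceless Hermitian matrix
$\sK=-\ri\sum_sD_s\otimes\gamma^s$. With $\pi=-\ri\nabla_y$, the Hamiltonian of
the off-diagonal entries is defined as
\[
\Hod(Z)=\sprod{\pi}{\sG\pi}+\sprod{y}{\sV_0y}+2\,\rd\Gamma(\sK).
\]

\medskip\noindent{\it Two blocks.}
For $\bn=(k,N-k)$ we write $\tilde H_k$ and $\tilde\cH_k$ instead of $H_\bn$ and
$\cH_\bn$. Let us compute $H$ on the slice in this case. Since now
$[\fm,\fm]\subset\fl$,
\[
V(Z+y)=V(Z)+\sprod{y}{\sV y}+V(y).
\]
Let $(e_\mu)$ be a real orthonormal basis of $\fm$, and let
$\xi_\mu=-D_d^{-1}e_\mu$, so that $[\xi_\mu,Z_d]=e_\mu$. Invariance under the gauge
transformations generated by $\xi_\mu$ shows that the momentum in the direction
$e_\mu$ of the variable $X_d$ acts as $-(\Lambda^0_\mu+\Lambda^1_\mu+\Lambda^2_\mu)$,
where
\[
\Lambda^0_\mu=\sum_i\sprod{D_iD_d^{-1}e_\mu}{\pi_i},\qquad
\Lambda^1_\mu=\sum_i\sprod{[\xi_\mu,y_i]}{-\ri\nabla_{Z_i}},\qquad
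\Lambda^2_\mu=\ri\,\rd\rho(\xi_\mu).
\]
These operators are symmetric, and $\pi^2+\sum_\mu(\Lambda_\mu^0)^2=\sprod{\pi}{\sG\pi}$.
Inserting them into the quadratic form of $-\Delta$, we obtain the exact formula
\begin{equation}\label{eq:split}
H=H_\fl+\Hod(Z)+R,
\end{equation}
\begin{equation}\label{eq:R}
\begin{split}
R={}&\sprod{y}{(\sV-\sV_0)y}
+\sum_\mu\Big(\{\Lambda^0_\mu,\Lambda^1_\mu\}+2\Lambda^0_\mu\Lambda^2_\mu
+(\Lambda^1_\mu+\Lambda^2_\mu)^2\Big)\\
&+H_F(y)+V(y)+\delta^{-1/2}(\Delta\delta^{1/2}).
\end{split}
\end{equation}

\section{The Spectrum of $H$}\label{sec:spec}

\subsection{Dressed Block States}

Let $\bn$ be arbitrary and $\gap(Z)>0$. From $\{\sK,\gamma^d\}=-2\ri D_d$ we get
$|\sK|\geq\gap(Z)$. In the variable $\sG^{-1/2}y$, the bosonic part of $\Hod(Z)$
is a harmonic oscillator with frequency matrix $M$. Therefore $\Hod(Z)$ has a
simple lowest eigenvalue
\[
e(Z)=(d-1)\Tr_\R M-\tfrac12\Tr_\R|\sK|,
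\]
and the rest of its spectrum lies above $e(Z)+2\gap(Z)$. The ground state is
$\Phi_Z=\varphi_Z\otimes\chi_Z$. Here $\varphi_Z$ is the positive normalized
multiple of $\exp(-\frac12\sprod{y}{\sG^{-1/2}M\sG^{-1/2}y})$, and $\chi_Z$ is the
Slater determinant of the negative spectral subspace of $\sK$.

The phase of $\chi_Z$ is fixed as follows. Put
$Z^\tau=(\tau Z_1,\dots,\tau Z_{d-1},Z_d)$. At $\tau=0$ the negative subspace is
$\fm\otimes\ker(\gamma^d+1)$, independently of $Z$, and we choose its Slater
determinant once and for all. This vector is $L$-invariant, because $\xi\in\fl$
acts by $\rd\Gamma(\ad\xi\otimes1)-\frac12\Tr_\C(\ad\xi\otimes1)$. We define
$\chi_Z$ by parallel transport from $\tau=0$ to $\tau=1$. Then $\Phi_Z$ is smooth
and $L$-equivariant, and
\begin{equation}\label{eq:scale}
\Phi_{rZ}(y)=\mathrm{const}(r)\,\Phi_Z(r^{1/2}y).
\end{equation}

The next lemma expresses the cancellation between bosons and fermions. It does not
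require the blocks to be small compared to their distance.

\begin{lemma}\label{lm:cancel}
Fix $c>0$. Let $\gap(Z)\geq cr$ and $|Z|\leq r/c$, and put $\kappa=V(Z)^{1/2}$.
Then
\begin{enumerate}
\item[i)] $\|\sV-\sV_0\|\lesssim\kappa$;
\item[ii)] $|e(Z)|+|\sprod{\Phi_Z}{\sprod{y}{(\sV-\sV_0)y}\Phi_Z}|\lesssim\kappa^2r^{-3}$;
\item[iii)] $|\sprod{\Phi_Z}{\nabla_Z\Phi_Z}|\lesssim\kappa r^{-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By homogeneity we may take $r=1$. The $D_s$ commute up to $O(\kappa)$. By Cauchy's
formula, this property is inherited by the inverses and square roots used below.
Put $a=D_d$ and $f_{ij}=[D_i,D_j]$.

i) Since $M^2+\sum_jD_j^2=-a^2$, multiplying out gives $\sG\sV=M^2+O(\kappa)$.
As $[\sG,M]=O(\kappa)$, this proves i). It also shows that $[\sG,\sV]=O(\kappa)$.

ii) We have $\sK^2=M^2-\sum_{s<s'}[D_s,D_{s'}]\otimes\gamma^s\gamma^{s'}$. Expand
$\Tr(\sK^2)^{1/2}$ around $M^2$. The first order term vanishes, because
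$\gamma^s\gamma^{s'}$ is traceless. Hence $e(Z)=O(\kappa^2)$.

The second quantity in ii) equals
$\frac12\Tr_\R M^{-1}(\sG^{1/2}\sV\sG^{1/2}-M^2)$. We use
\[
\sG^{1/2}M^{-1}\sG^{1/2}=\tfrac12\{\sG,M^{-1}\}-\tfrac12[\sG^{1/2},[\sG^{1/2},M^{-1}]].
\]
The double commutator contributes $O(\kappa^2)$, as one commutator can be moved
onto $\sV$ under the trace. It remains to estimate $\Tr M^{-1}(\sG\sV-M^2)$. An
exact computation gives
\[
\sum_{i,j}\sG_{ij}\sV_{ji}-(d-1)M^2
=\sum_iD_ia^{-2}[a^2,D_i]+\sum_{i,j}D_ia^{-2}[D_j,f_{ij}].
\]
In a trace containing one factor of size $O(\kappa)$, the other factors can be
reordered at a cost $O(\kappa^2)$. So the second sum contributes $O(\kappa^2)$.
Up to such errors, the first one contributes
\[
2\sum_i\Tr\big(M^{-1}a^{-1}D_i[a,D_i]\big)
\simeq-\Tr\big(M^{-1}a^{-1}[a,M^2]\big)\simeq-2\Tr\big(a^{-1}[a,M]\big)=0 .
\]

iii) The real function $\varphi_Z$ does not contribute. Consider $\chi$ and
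$S=\operatorname{sgn}\sK$ at the point $Z^\tau$. A dot denotes $\partial_\tau$,
and a prime denotes a directional derivative with respect to $Z$. Since
$\sprod{\chi}{\dot\chi}=0$, the formula for the curvature of a family of Slater
determinants gives
\[
|\partial_\tau\sprod{\chi}{\chi'}|
=|\sprod{\dot\chi}{\chi'}-\sprod{\chi'}{\dot\chi}|=\tfrac14|\Tr_\C(S\dot SS')|.
\]
Differentiating $S\sK=\sK S$ and $S^2=1$, we find
\begin{equation}\label{eq:syl}
|\sK|S'+S'|\sK|=\sK'-S\sK'S,
\end{equation}
and the same equation for $\dot S$. We now compute modulo $O(\kappa)$. Then
$|\sK|\simeq M$ and $S\simeq M^{-1}\sK$, and $M$ commutes with $\sK$ and
$\dot\sK$. The equation for $\dot S$ thus yields
$S\dot S\simeq\frac12M^{-2}[\sK,\dot\sK]$. This matrix commutes with $M$ and
anticommutes with $S$, so \eqref{eq:syl} implies
\[
\Tr(S\dot SS')\simeq\Tr(M^{-1}S\dot S\sK')
\simeq\tfrac12\Tr\big(M^{-3}[\sK,\dot\sK]\sK'\big)=0 .
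\]
The last trace vanishes because each term contains three $\gamma$-matrices.
Since $\chi'=0$ at $\tau=0$, integration over $\tau$ proves iii).
\end{proof}

\subsection{Decoupling of Two Blocks}\label{sec:dec}

Let $\bn=(k,N-k)$. We define the {\it dressing map} $J=J_k:\tilde\cH_k\to\cH_N$ by
\[
(Ju)(Z,y)=u(Z)\otimes\Phi_Z(y)\qquad\text{on }\Sigma_\bn .
\]
It is a partial isometry with $J^*J=1(\gap(Z)>0)$. We put $\Pi=JJ^*$ and
\[
A=A_r(c)=\{X:\ |X|\leq r/c,\ \gap_{k,d}(X)\geq cr\}.
\]
The same symbol denotes the set of $Z\in\fl^d$ with $|Z|\leq r/c$ and
$\gap(Z)\geq cr$. On both spaces we use the norms
\[
\|u\|_n=\sum_{a+b\leq n}r^{-(a+b)/2}\|V^{a/2}\nabla^bu\|,
\]
which are controlled by Lemma~\ref{lm:apriori}.

\begin{lemma}\label{lm:BO}
Let $u\in\tilde\cH_k$ and $\Psi\in\cH_N$ be smooth and supported in $A_r(c)$. Put
$\cR=HJ-J\tilde H_k$. Then
\begin{gather}
\|\cR u\|\lesssim r^{-1/2}\|u\|_2,\qquad\|J^*\cR u\|\lesssim r^{-2}\|u\|_2,
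\label{eq:BO1}\\
\|(1-\Pi)\Psi\|\lesssim r^{-1}\|(1-\Pi)H\Psi\|+r^{-3/2}\|\Psi\|_4 .\label{eq:BO2}
\end{gather}
\end{lemma}

\begin{proof}
The function $Ju$ is smooth and rapidly decreasing, hence in $D(H)$. By
\eqref{eq:split},
\[
\cR u=-2\nabla u\cdot\nabla_Z\Phi_Z-u\,\Delta_Z\Phi_Z+e(Z)u\Phi_Z+R(u\Phi_Z).
\]
By \eqref{eq:scale}, the operators $y$, $\pi$ and $\nabla_Z$, applied to $\Phi_Z$,
count as $r^{-1/2}$, $r^{1/2}$ and $r^{-1}$. The operators $\nabla_Z$ and $\kappa$,
applied to $u$, count as $r^{1/2}$, and at most two of them occur in any term.
Moreover, $\xi_\mu=O(r^{-1})$. Hence the terms containing $\Delta_Z\Phi_Z$, $e(Z)$,
$(\Lambda^1_\mu+\Lambda^2_\mu)^2$, $V(y)$ and $\Delta\delta^{1/2}$ are
$O(r^{-2})\|u\|_2$. The five other terms are $O(r^{-1/2})\|u\|_2$.

We apply $J^*$ to these five terms. Those containing $\nabla_Z\Phi_Z$ and
$\sV-\sV_0$ become $O(r^{-2})\|u\|_2$, by Lemma~\ref{lm:cancel}. Those containing
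$H_F(y)$ and $\Lambda^0_\mu\Lambda^2_\mu$ vanish, because they are odd in $y$.
Finally, consider $\{\Lambda^0_\mu,\Lambda^1_\mu\}$. If its $Z$-derivative falls on
$\Phi_Z$, the term is $O(r^{-2})\|u\|$. If it falls on $u$, the coefficient is a
linear combination of the expectations $\sprod{\varphi_Z}{\{\pi_\alpha,y_\beta\}\varphi_Z}$,
which vanish since $\varphi_Z$ is real. This proves \eqref{eq:BO1}.

On the slice, $D_dy_i$ is the $\fm$-component of $[X_d,X_i]$. On $A$ we therefore
have $|y|\lesssim r^{-1}V(X)^{1/2}$ and $V(Z)\lesssim V(X)$. The same power
counting gives $\|R\Psi\|\lesssim r^{-1/2}\|\Psi\|_4$, and the same bound holds
for $[\Delta_Z,\Pi]\Psi$. With $\Psi^\perp=(1-\Pi)\Psi$, it follows that
\[
\|(H_\fl+\Hod)\Psi^\perp\|\leq\|(1-\Pi)H\Psi\|+Cr^{-1/2}\|\Psi\|_4 .
\]
On the range of $1-\Pi$ we have $\Hod\geq2cr-Cr^{-3}V(Z)$. For large $r$,
Lemma~\ref{lm:melin} gives $H_\fl-Cr^{-3}V(Z)\geq-cr$ on functions supported in
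$|Z|\leq r/c$. Hence $\sprod{\Psi^\perp}{(H_\fl+\Hod)\Psi^\perp}\geq cr\|\Psi^\perp\|^2$,
and \eqref{eq:BO2} follows. For bounded $r$ it is trivial.
\end{proof}

For an operator $T$ between two of the spaces $\cH_N,\tilde\cH_k$, we write
$T=O_A(r^m)$ if $\|1_AT\|+\|T1_A\|\lesssim r^m$ for every $c$. We call $T$ {\it
local} if for every $c$ there is a $c'$ such that, with $A'=A_r(c')$,
\[
\|1_AT(1-1_{A'})\|+\|(1-1_{A'})T1_A\|=O(r^{-\infty}).
\]
The map $J$ is local, by Gaussian decay and because $1_AJ=1_AJ1_A$. By
Appendix~\ref{sec:loc}, smooth functions of $H$ and $\tilde H_k$ are local, and so
are their commutators with Lipschitz functions. All these operators remain local
after multiplication by a Lipschitz function. In products we may thus insert
cutoffs $1_{A'}$ between the factors, and we do so without comment.

\begin{prop}\label{prop:dec}
Let $g\in C_0^\infty(\R)$, and let $f$ be a real, gauge invariant Lipschitz
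function. Then
\begin{align}
g(H)-Jg(\tilde H_k)J^*&=O_A(r^{-3/2}),\label{eq:dec1}\\
[g(H),f]-J[g(\tilde H_k),f]J^*&=O_A(r^{-1/2}).\label{eq:dec2}
\end{align}
If $f=|X|$ or $f=\sigma_{k,d}$, the error in \eqref{eq:dec2} is $O_A(r^{-5/4})$.
For $g$ supported in a fixed compact set, the constants are bounded by finitely
many derivatives of $g$.
\end{prop}

\begin{proof}
Let $\psi$ be a unit vector supported in $A_r(c)$. Let $g_\ell$ be the truncation
\eqref{eq:trunc}, with $\ell$ a small multiple of $r$. Then $\Psi=g_\ell(H)\psi$ is
smooth and supported in $A_r(c/2)$. We apply \eqref{eq:BO2} to $H\Psi$ and then
to $\Psi$. With Lemma~\ref{lm:apriori}, this gives
\begin{equation}\label{eq:a1}
\|(1-\Pi)g(H)1_A\|\lesssim r^{-3/2}.
\end{equation}
Next, let $\zeta\in C_0^\infty(\R)$ equal $1$ near $0$. We repeat the argument
for the function $\zeta(\lambda/r)(\lambda+1)^{-1}$, using \eqref{eq:BO2} only
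once. This function differs from $(\lambda+1)^{-1}$ by $O(r^{-1})$. So
$Q=(H+1)^{-1}$ satisfies
\begin{equation}\label{eq:a2}
\|(1-\Pi)Q1_A\|\lesssim r^{-1}.
\end{equation}

Put $\tilde Q=(\tilde H_k+1)^{-1}$. For a unit vector $u_0$ supported in $A$, let
$u=\tilde Q_\ell u_0$. Then $u$ is supported in $A_r(c/2)$, we have
$\|u\|_2\lesssim1$, and
\[
(QJ-J\tilde Q)u_0=-Q\cR u+O(r^{-\infty}).
\]
The bounds \eqref{eq:BO1} extend to $u$ by density. Writing
$\cR u=(1-\Pi)\cR u+JJ^*\cR u$ and using \eqref{eq:a2}, we obtain
$QJ-J\tilde Q=O_A(r^{-3/2})$. The operators $e^{\ri\tau Q}$ and $e^{\ri\tau\tilde Q}$
are local, with constants polynomial in $\tau$. By Duhamel's formula,
$e^{\ri\tau Q}J-Je^{\ri\tau\tilde Q}=O_A(r^{-3/2})$, again with polynomial
constants. Now $g(H)$ is a $C_0^\infty$-function of $Q$. Fourier transformation
gives $g(H)J-Jg(\tilde H_k)=O_A(r^{-3/2})$, and with \eqref{eq:a1} this proves
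\eqref{eq:dec1}.

Since $|f(Z+y)-f(Z)|\lesssim|y|$, the $n$-fold commutator of $f$ with $J$ is
$O_A(r^{-n/2})$. The first commutator $fJ-Jf$ vanishes for $f=\sigma_{k,d}$. It is
$O_A(r^{-2})$ for $f=|X|$, because $|X|^2=|Z|^2+|y|^2$. Let $E$ be the left side
of \eqref{eq:dec1}, multiplied by $1_A$ on both sides. Its iterated commutators
with $f$ are bounded uniformly in $r$. The Landau--Kolmogorov inequality for the
function $\tau\mapsto e^{\ri\tau f}Ee^{-\ri\tau f}$ gives
\[
\|[E,f]\|\lesssim\|E\|^{5/6}\|\ad_f^6E\|^{1/6}\lesssim r^{-5/4}.
\]
Together with the bounds on $fJ-Jf$, this proves the remaining claims.
\end{proof}

By (F3), the same construction works for every axis. For $\nu=(k,s)$ we denote
the corresponding dressing map by $J_\nu$.

\subsection{The Positive Commutator}

For real $f\in C_0^\infty(\R)$ we define, on compactly supported vectors,
\[
T_f=-f(H)\,[H,[H,|X|^2]]\,f(H).
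\]
This makes sense because $f(H)$ maps such vectors to rapidly decreasing ones. Let
$\cT_N$ be the countable set of all sums $E_1+\dots+E_q$, where $E_a$ is an
eigenvalue of $H_{n_a}$ and $\sum_an_a=N$. The sums with $q\geq2$ are the {\it
thresholds}.

\begin{prop}\label{prop:mourre}
The operator $T_f$ is bounded. Let $\lambda\geq0$, and let $f=1$ near $\lambda$.
For every $a<0$ there is an open interval $\Delta\ni\lambda$ such that
\begin{equation}\label{eq:mourre}
1_\Delta(H)T_f1_\Delta(H)\geq a\,1_\Delta(H).
\end{equation}
If $\lambda\notin\cT_N$, this holds with some $a>0$. Eigenvalues of $H$ that are
not thresholds have finite multiplicity, and eigenvalues can accumulate only at
thresholds.
\end{prop}

\begin{proof}
We use induction on $N$; the case $N=1$ is trivial. Let $\varrho_N^\delta(\lambda)$
be the supremum of the $a\leq1$ for which \eqref{eq:mourre} holds with
$\Delta=(\lambda-\delta,\lambda+\delta)$ and $f=1$ on $\Delta$. It is upper
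semicontinuous in $\lambda$. Put $\varrho_N=\lim_{\delta\downarrow0}\varrho_N^\delta$.

\medskip\noindent{\it Step 1. Two decoupled blocks.}
The analog of $T_f$ for $\tilde H_k=p^2+H_k+H_{N-k}$ is
\[
\tilde T_{f,k}=f(\tilde H_k)(8p^2+T'+T'')f(\tilde H_k),
\]
where $T'$ and $T''$ belong to the two blocks and have a cutoff equal to $1$ on
$[0,\sup\supp f]$. It is bounded by the induction hypothesis. The operator $T'$
commutes with $p^2+H_{N-k}$. In the spectral representation of the latter we see
that $T'\geq\varrho_k^\delta(\lambda-p^2-H_{N-k})$, as a form on the subspace
$|\tilde H_k-\lambda|<\delta$. The same holds for $T''$. As $\delta\downarrow0$,
compactness shows that the resulting lower bounds for $\tilde T_{f,k}$ have a
limit of at least
\[
8\lambda_0+\varrho_k(\lambda_1)+\varrho_{N-k}(\lambda_2),
\]
for some $\lambda_0,\lambda_1,\lambda_2\geq0$ with sum $\lambda$. This number is
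non-negative. It is positive if $\lambda$ is not a threshold.

\medskip\noindent{\it Step 2. Localization.}
Choose a real $g\in C_0^\infty(\R)$ with $g(\lambda)=\lambda$ on $\supp f$, and put
$v=\ri[g(H),|X|]$. Then
\begin{equation}\label{eq:TB}
T_f=\ri[g(H),B],\qquad B=f(H)\big(|X|v+v|X|\big)f(H).
\end{equation}
Each term contains one factor $|X|$. So Proposition~\ref{prop:dec} gives
$T_f-J_k\tilde T_{f,k}J_k^*=O_A(r^{-1/4})$, and likewise for the other axes.

By \eqref{eq:gap}, there are real, gauge invariant Lipschitz functions with
$j_0^2+\sum_\nu j_\nu^2=1$ and $|\nabla j_\nu|\lesssim(1+|X|)^{-1}$, such that $j_0$
has compact support and $\gap_\nu\gtrsim1+|X|$ on $\supp j_\nu$. For large $|X|$
one may take the normalized functions $(\sigma_\nu/\max_\mu\sigma_\mu-\vartheta_0)_+$.
Call a bounded operator {\it negligible} if its compression to $\{|X|\geq r\}$
tends to zero in norm as $r\to\infty$. By Lemma~\ref{lm:comm} and \eqref{eq:TB},
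the localization errors $[j_\nu,[j_\nu,T_f]]$ are $O(r^{-1})$ on the shell
$|X|\sim r$. Summing over dyadic $r$, we find that
\[
T_f-\sum_{\nu=(k,s)}j_\nu J_\nu\tilde T_{f,k}J_\nu^*j_\nu
\qquad\text{and}\qquad
f(H)^2-\sum_{\nu=(k,s)}j_\nu J_\nu f(\tilde H_k)^2J_\nu^*j_\nu
\]
are negligible. In particular, $T_f$ is bounded.

By elliptic regularity, $1(|X|\leq r)1_\Delta(H)$ is compact for bounded $\Delta$.
So negligible operators become compact between spectral projections of $H$. We
take $f$ with small support and use Step 1. For $\Delta$ small, we obtain
\begin{equation}\label{eq:mK}
1_\Delta(H)T_f1_\Delta(H)\geq a\,1_\Delta(H)+\mathcal K,\qquad\mathcal K\text{ compact}.
\end{equation}
Here $a<0$ is arbitrary, and we can take $a>0$ if $\lambda$ is not a threshold.

\medskip\noindent{\it Step 3. The virial theorem.}
Let $P=1_{\{\lambda\}}(H)$. We claim that $PT_fP=0$. Let $\zeta_r=\zeta(|X|/r)$,
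with $\zeta\in C_0^\infty(\R)$ equal to $1$ near $0$. Then $\|B\zeta_r\|\lesssim r$
and $P[g(H),\zeta_rB\zeta_r]P=0$. The operators $r[g(H),\zeta_r]$ are uniformly
bounded and tend to zero on compactly supported vectors, hence strongly. The claim
follows as $r\to\infty$. With \eqref{eq:mK}, it proves the statement about
eigenvalues.

\medskip\noindent{\it Step 4. Removing $\mathcal K$.}
Given $\epsilon>0$, choose a projection $P'\leq P$ of finite rank with
$\|(P-P')\mathcal K\|\leq\epsilon$. Then shrink $\Delta$ until
$(1_\Delta(H)-P)\mathcal K$ and $P'T_f(1_\Delta(H)-P)$ have norms at most
$\epsilon$. By Step 3 and \eqref{eq:mK},
\[
1_\Delta(H)T_f1_\Delta(H)\geq a(1_\Delta(H)-P')-4\epsilon\,1_\Delta(H).
\]
Thus $\varrho_N(\lambda)\geq0$. If $\lambda\notin\cT_N$, then $P'=0$ and $a>0$, so
$\varrho_N(\lambda)>0$.
\end{proof}

\section{Scattering Theory}\label{sec:scatt}

\subsection{The Wave Operators}

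We define the {\it scattering identification} $I_\bn:\cH_\bn\to\cH_N$ by
\[
(I_\bn u)(Z,y)=u(Z)\otimes\Phi_z(y)\qquad\text{on }\Sigma_\bn .
\]
The dressing now depends only on the centers $z$ of the blocks. Note that
$\gap(z)\geq\gap(Z)>0$. The vector $\Phi_z$ is a tensor product, with one Gaussian
and one Slater determinant for each matrix entry above the diagonal blocks. Let
$\cH_n^{\rm pp}$ be the closed span of the eigenvectors of $H_n$, and let $P_\bn$
be the projection onto $L^2(\fz^d;\F(\fz))\otimes\bigotimes_a\cH^{\rm pp}_{n_a}$.
For $\bn=(N)$ we put $I_\bn=1$ and $\gap=+\infty$.

\begin{theorem}[Asymptotic Completeness]\label{thm:main}
Let $d\in\{3,5,9\}$ and $N\geq1$. For every ordered tuple $\bn$ with sum $N$, the
limits
\[
\Omega^\pm_\bn=\slim_{t\to\pm\infty}e^{\ri tH}I_\bn e^{-\ri tH_\bn}P_\bn
\]
exist. They are partial isometries with initial projections
$1(\gap(\pm p)>0)P_\bn$, and they intertwine $H_\bn$ with $H$. For each sign their
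ranges are mutually orthogonal and span $\cH_N$.

Consequently, $H$ has no singular continuous spectrum, and the scattering matrix
$\big((\Omega^+_{\bn})^*\Omega^-_{\bn'}\big)_{\bn,\bn'}$ is unitary from the sum of
the incoming initial spaces onto the sum of the outgoing ones.
\end{theorem}

\noindent{\it Remark.} The condition $\gap(\pm p)>0$ lists the clusters in the
order of the $d$-th components of their velocities. Up to a null set, every
unordered collection of clusters therefore occurs exactly once, as it should for
indistinguishable particles.

\medskip
We treat $t\to+\infty$ and drop the sign; the other limit is handled in the same
way. Let $u=P_\bn u$ and $u_t=e^{-\ri tH_\bn}u$. In the state $u_t$, the
distribution of $Z-z$ is tight, uniformly in $t$. The distribution of $z/t$
converges to that of $2p$, which is absolutely continuous. Hence, for bounded
continuous invariant functions $f$,
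\begin{equation}\label{eq:free}
f(Z/t)u_t-f(2p)u_t\to0,\qquad\|I_\bn u_t\|\to\|1(\gap(p)>0)u\|.
\end{equation}
By \eqref{eq:scale}, the off-diagonal entries tend to zero in probability in the
state $I_\bn u_t$. So also $f(X/t)I_\bn u_t-I_\bn f(2p)u_t\to0$.

\begin{lemma}\label{lm:chain}
Let $\bn=(\bn',\bn'')$, where the entries of $\bn'$ have sum $k$. Then, up to a
constant phase,
\[
J_k(1\otimes I_{\bn'}\otimes I_{\bn''})u_t-I_\bn u_t\to0 .
\]
\end{lemma}

\begin{proof}
Fixing the gauge in two stages leads to the slice $\Sigma_\bn$, and the Jacobians
multiply to $\delta$. Let $y'$ denote the off-diagonal entries inside the two
large blocks. Superscripts indicate the block structure. The two vectors are
$u_t(Z)$ times
\[
\Phi^{\bn'}_z\otimes\Phi^{\bn''}_z\otimes\Phi^{(k,N-k)}_{Z+y'}
\qquad\text{and}\qquad\Phi^\bn_z,
\]
respectively. They would agree up to a constant phase if $Z+y'$ were replaced by
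$z$. Indeed, the parallel transport that defines $\chi_z$ acts on each matrix
entry separately, and each entry carries the even number $d-1$ of fermions. Up to
an arbitrarily small error, we may assume that $z/t$ lies in a compact subset of
$\{\gap>0\}$ and that $|Z-z|+|y'|\leq t^{1/2}$. The replacement then costs
$O(t^{-1/2})$, by \eqref{eq:scale}.
\end{proof}

\subsection{The Modified Hamiltonian}

From now on $N\geq2$. Fix $E>0$ and a real $g\in C_0^\infty(\R)$ with
$g(\lambda)=\lambda$ on $[0,E+1]$. The bounded operators
\[
h=g(H),\qquad\tilde h_k=g(\tilde H_k)
\]
generate the physical dynamics on states of energy at most $E+1$. The next lemma
says that the force on $\sigma_\nu$ decays at an integrable rate.

\begin{lemma}\label{lm:force}
Let $g_1,g_2\in C_0^\infty(\R)$ and $B_r=\{|X|\leq r/c,\ \gap_\nu\geq cr\}$. Then
\[
\big\|1_{B_r}[g_1(H),[g_2(H),\sigma_\nu]]\big\|\lesssim r^{-5/4}.
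\]
The same bound holds on $\tilde\cH_k$, with $\tilde H_k$ in place of $H$, for all
$k$ and $\nu$.
\end{lemma}

\begin{proof}
By (F3) we may take $\nu=(k,d)$ in the first claim. Proposition~\ref{prop:dec}
lets us replace $H$ by $\tilde H_k$. On $\{\gap(Z)>0\}$, the function
$\sigma_{k,d}$ is linear in $z$. For such a function the double commutator
vanishes, because $\ri[g_2(\tilde H_k),z]=2p\,g_2'(\tilde H_k)$. Locality now gives
the first claim.

For the second claim let $\nu=(l,s)$. The set $B_r\cap\fl^d$ splits into pieces at
mutual distances $\gtrsim r$, according to how many of the $l$ largest eigenvalues
of $-\ri Z_s$ belong to each block. In a neighborhood of a piece, of width
comparable to $r$, the function $\sigma_\nu$ is a linear combination of a
component of $z$ and of at most one eigenvalue sum for each block. The gaps
belonging to these sums are at least $\gap_\nu$. We write
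\[
g_a(\tilde H_k)=\int\rd\tau\,\hat g_a(\tau)\,
e^{\ri\tau p^2}\zeta(p^2)\otimes e^{\ri\tau H_k}\zeta(H_k)\otimes
e^{\ri\tau H_{N-k}}\zeta(H_{N-k}),
\]
with a Schwartz function $\hat g_a$ and a suitable $\zeta\in C_0^\infty(\R)$. The
first claim applies to each block, with constants polynomial in $\tau$.
\end{proof}

\subsection{Existence of the Asymptotic Observable and of the Inverse Wave Operator}

Fix $\epsilon,\eta\in(0,1]$. We define a vector $x=x(t,X)\in\R^n$, with
$n=1+d(N-1)$, by
\[
x_0=\epsilon t,\qquad x_{k,d}=\sigma_{k,d}(X),\qquad x_{k,i}=\eta\,\sigma_{k,i}(X)\quad(i<d).
\]
The associated velocities $v_0=\epsilon$ and $v_\nu=\ri[h,x_\nu]$ are bounded
operators. In this subsection, sums over $\mu$ and $\nu$ include the index $0$.

We need a smooth substitute for $\max x$. Fix $\vartheta_1\in(\vartheta_0,1)$. Let
$\omega$ be smooth, with $\omega=0$ on $(-\infty,\vartheta_1]$, $\omega''>0$ on
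$(\vartheta_1,\infty)$ and $\omega(1)=1$. For $\max x>0$, define $F(x)$ and
$G_k(x)$ by
\[
\sum_\nu\omega(x_\nu/F)=1,\qquad G_k=F\,\omega(x_{k,d}/F).
\]
Then $\max x\leq F\leq\vartheta_1^{-1}\max x$. Define $\bar F$ in the same way as
$F$, from a function $\bar\omega$ with $\vartheta_0$ in place of $\vartheta_1$. We
choose $\bar\omega$ so steep that $\sup(\bar F/\max x)<\vartheta_1/\vartheta_0$.

Let $G$ be one of the functions $F,\bar F,G_k$, and denote its partial derivatives
by Greek subscripts. It is smooth and homogeneous of degree one, and
$|\partial^\alpha G|\lesssim(\max x)^{1-|\alpha|}$. By \eqref{eq:gap},
\begin{equation}\label{eq:supp}
\gap_\nu\gtrsim t+|X|\ \text{ on }\supp\partial_\nu G\quad(\nu\neq0),\qquad
\gap_{k,d}\gtrsim t+|X|\ \text{ on }\supp G_k .
\end{equation}
Implicit differentiation gives
\[
\bar F''(\xi,\xi)=\frac{\sum_\nu\bar\omega''(x_\nu/\bar F)\,|\xi_\nu-\beta x_\nu|^2}
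{\sum_\nu\bar\omega'(x_\nu/\bar F)\,x_\nu},\qquad\beta=\bar F'(\xi)/\bar F .
\]
So $\bar F$ is convex. The Hessians of $F$ and $G_k$ annihilate $x$, and they
involve only indices with $x_\nu\geq\vartheta_1\max x$. For those indices,
$\bar\omega''(x_\nu/\bar F)$ is bounded below by a positive constant. Hence
\begin{equation}\label{eq:dom}
|G''(\xi,\xi')|\lesssim\bar F''(\xi,\xi)^{1/2}\,\bar F''(\xi',\xi')^{1/2}.
\end{equation}

We put $b_G(t)=\operatorname{Re}\sum_\nu\partial_\nu G(x)\,v_\nu$, which is bounded
uniformly in $t\geq1$. A tilde marks the corresponding objects for $\tilde h_k$.

\begin{prop}\label{prop:W}
\begin{enumerate}
\item[i)] The asymptotic observable
\[
W_G=\slim_{t\to\infty}e^{\ri th}b_G(t)e^{-\ri th}
\]
exists and commutes with $H$. For $\psi\in D(|X|)$,
\begin{equation}\label{eq:pos}
W_G\psi=\lim_{t\to\infty}e^{\ri th}G(x/t)e^{-\ri th}\psi .
\end{equation}
Thus $W_G$ is the strong resolvent limit of the operators on the right. The same
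statements hold on $\tilde\cH_k$.
\item[ii)] Let $G=G_k$. The inverse wave operator
\[
W_k^+=\slim_{t\to\infty}e^{\ri t\tilde h_k}J_k^*b_G(t)e^{-\ri th}
\]
exists. If $\psi$ has energy at most $E$, then
\begin{equation}\label{eq:split2}
e^{-\ri tH}W_G\psi-J_ke^{-\ri t\tilde H_k}W_k^+\psi\to0 .
\end{equation}
\item[iii)] Let $G=G_k$. If $u\in\tilde\cH_k$ has energy at most $E$, then
$e^{\ri tH}J_ke^{-\ri t\tilde H_k}\tilde W_Gu$ converges.
\end{enumerate}
\end{prop}

\begin{proof}
i) Let $\mathbf D=\partial_t+\ri[h,\cdot\,]$. Lemma~\ref{lm:comm} gives
\[
\mathbf DG(x)=b_G+O(t^{-1}),\qquad
\mathbf D\,\partial_\nu G(x)=\sum_\mu v_\mu G_{\mu\nu}(x)+O(t^{-2}).
\]
By \eqref{eq:supp} and Lemma~\ref{lm:force}, summed over dyadic $r\geq t$, we have
$\partial_\nu G(x)[h,v_\nu]=O(t^{-5/4})$. Therefore
\begin{equation}\label{eq:Db}
\mathbf Db_G=\sum_{\mu,\nu}v_\mu G_{\mu\nu}(x)v_\nu+O(t^{-5/4}).
\end{equation}
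Put $q_t(\psi)=\sum\sprod{v_\mu\psi}{\bar F_{\mu\nu}(x)v_\nu\psi}\geq0$ and
$\psi_t=e^{-\ri th}\psi$. Integrating \eqref{eq:Db} for $G=\bar F$ yields the
propagation estimate
\begin{equation}\label{eq:PE}
\int_1^\infty q_t(\psi_t)\,\rd t\lesssim\|\psi\|^2 .
\end{equation}
By \eqref{eq:dom}, \eqref{eq:Db} and \eqref{eq:PE}, the variation of
$\sprod{\phi_t}{b_G\psi_t}$ on $[T,\infty)$ is at most
\[
C\|\phi\|\Big[\Big(\int_T^\infty q_t(\psi_t)\,\rd t\Big)^{1/2}+T^{-1/4}\|\psi\|\Big].
\]
So the strong limit exists. The computation leading to \eqref{eq:Db} also gives
\begin{equation}\label{eq:com}
[g_1(H),b_G]=O(t^{-1}),\qquad g_1\in C_0^\infty(\R).
\end{equation}
Hence $W_G$ commutes with $H$. The domain $D(|X|)$ is invariant under $e^{-\ri th}$,
since $[h,|X|]$ is bounded. Averaging $\mathbf DG=b_G+O(t^{-1})$ over $[1,t]$
proves \eqref{eq:pos}. The proof for $\tilde h_k$ is the same.

ii) Let $\mathbf1$ be the indicator function of the set of $X$ with
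$x(t,X)\in\supp G$. Then $b_G=\mathbf1b_G\mathbf1+O(t^{-1})$. Up to
$O(t^{-\infty})$, the operator $b_G$ is supported in a region
$\gap_{k,d}\gtrsim t+|X|$. Thus \eqref{eq:dec1} gives
$(\tilde h_kJ^*-J^*h)b_G=O(t^{-3/2})$. With $u_t=e^{-\ri t\tilde h_k}u$, we get from
\eqref{eq:dom} and \eqref{eq:Db}
\[
\Big|\frac{\rd}{\rd t}\sprod{u_t}{J^*b_G\psi_t}\Big|
\lesssim q'_t(Ju_t)^{1/2}q_t(\psi_t)^{1/2}+t^{-5/4}\|u\|\|\psi\|,
\]
where $q'_t$ is $q_t$ with $\bar F_{\mu\nu}$ replaced by $\mathbf1\bar F_{\mu\nu}$.
Proposition~\ref{prop:dec} gives $\mathbf1(v_\nu J-J\tilde v_\nu)=O(t^{-1/2})$.
Furthermore, $\bar F_{\mu\nu}=O(t^{-1})$ and
$\mathbf1(\bar F_{\mu\nu}J-J\bar F_{\mu\nu})=O(t^{-5/2})$. Finally, $J^*\mathbf1J$ is
multiplication by a function with values in $[0,1]$. It follows that
\[
q'_t(Ju)\lesssim\tilde q_t(u)+t^{-2}\|u\|^2 .
\]
We now use \eqref{eq:PE} for both dynamics. It shows that
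$e^{\ri t\tilde h_k}J^*b_Ge^{-\ri th}$ and its adjoint converge strongly.

By \eqref{eq:dec1} and \eqref{eq:com}, $W_k^+$ intertwines $H$ with $\tilde H_k$. If
$\psi$ has energy at most $E$, then $(1-JJ^*)b_G\psi_t\to0$, by \eqref{eq:dec1} and
\eqref{eq:com}. This proves \eqref{eq:split2}.

iii) By \eqref{eq:supp} and Proposition~\ref{prop:dec}, $b_GJ-J\tilde b_G\to0$ in
norm. So the limit in question is that of $e^{\ri th}b_GJe^{-\ri t\tilde h_k}u$,
which was shown to exist in ii).
\end{proof}

\subsection{Positivity of the Asymptotic Observable}

Define
\[
W=W(\epsilon,\eta)=\sum_{k=1}^{N-1}W_{G_k}.
\]
Each term is non-negative, by \eqref{eq:pos}. This observable responds only to the
growth of the single matrix $X_d$. Nevertheless, it detects every state that is
not bound.

\begin{theorem}[Positivity of the asymptotic observable]\label{thm:pos}
Let $\psi\neq0$ have energy at most $E$ and be orthogonal to $\cH^{\rm pp}_N$. Then
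$\sprod{\psi}{W(\epsilon,\eta)\psi}>0$ for some $\epsilon,\eta$.
\end{theorem}

\begin{proof}
{\it Step 1. If $\psi$ has energy at most $E$ and $|X|/t\to0$ in probability in the
state $\psi_t$, then $\psi\in\cH_N^{\rm pp}$.}

Take $\eta=1$. Then $F(x)\geq c_0|X|$, with $c_0>0$ independent of $\epsilon$.
Let $\lambda\in[0,E]\setminus\cT_N$, and choose $\Delta\subset(-1,E+1)$ and $a>0$ as
in Proposition~\ref{prop:mourre}. Let $\phi=\zeta(H)\phi_0$, where
$\zeta\in C_0^\infty(\Delta)$ and $\phi_0$ has compact support. Then
\[
\frac{\rd^2}{\rd t^2}\sprod{\phi_t}{|X|^2\phi_t}=\sprod{\phi_t}{T_f\phi_t}\geq a\|\phi\|^2 .
\]
By \eqref{eq:pos}, $\|W_F\phi\|^2\geq\frac12c_0^2a\|\phi\|^2$. By density, this
holds for all $\phi\in\Ran1_\Delta(H)$.

On the other hand, $F(x/t)\to\epsilon$ in probability in the state $\psi_t$. So
$W_F\psi=\epsilon\psi$, and the same equation holds for $1_\Delta(H)\psi$. For small
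$\epsilon$ we conclude that $1_\Delta(H)\psi=0$. The spectral measure of $\psi$ is
therefore carried by the countable set $\cT_N$.

\medskip\noindent{\it Step 2. If $W(\epsilon,\eta)\psi=0$ for all $\epsilon,\eta$, then
$X_d/t\to0$ in probability.}

By Proposition~\ref{prop:W}, $G_k(x/t)\to0$ in probability for every $k$. If
$x_{k,d}=\max x$, then $G_k(x/t)\geq\epsilon/n$. Hence, with probability tending to
one,
\[
m_d\leq\max\big(\epsilon t,\ \eta\max_{i<d}m_i\big).
\]
The distribution of $|X|/t$ is tight, since $[h,|X|]$ is bounded. As $\epsilon$ and
$\eta$ are arbitrary, the claim follows.

\medskip\noindent{\it Step 3. Rotations.}
Let $Q$ project onto the vectors of energy at most $E$ that are orthogonal to
$\cH_N^{\rm pp}$ and annihilated by all $W(\epsilon,\eta)$. We must show that $Q=0$.
For $O\in\mathrm{Spin}(d)$, let $Q_O$ be the conjugate of $Q$ under the
representation (F3). The resolvents of all the rotated observables $W$ are strong
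limits of operators $e^{\ri th}f_t(X)e^{-\ri th}$, with uniformly bounded functions
$f_t$. So they commute with each other. They also commute with $H$. Hence the
projections $Q_O$ commute.

Choose $O_1,\dots,O_d$ so that they move the $d$-th axis to $d$ linearly
independent directions. By Step 2, $|X|/t\to0$ in probability on the range of
$Q_{O_1}\cdots Q_{O_d}$. By Step 1, this product is zero. The $O_a$ can be taken
arbitrarily close to the identity, and then the product tends strongly to
$Q^d=Q$. Thus $Q=0$.
\end{proof}

\subsection{Asymptotic Completeness}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on $N$. For $N=1$ there is nothing to prove. For every $N$,
$\Omega_{(N)}$ is the projection onto $\cH_N^{\rm pp}$.

\medskip\noindent{\it Existence.}
Let $\bn\neq(N)$. By \eqref{eq:free}, the limit is zero on the range of
$1(\gap(p)\leq0)$. By linearity and density, it suffices to treat vectors
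$u=P_\bn u$ of bounded energy for which $2p$ lies in a small neighborhood of a
given $w\in\fz^d$ with $\gap(w)>0$. We take $E$ larger than the energy of $u$.

Choose $k$ so that $\sigma_{k,d}(w)$ is maximal. Then $\gap_{k,d}(w)>0$, by
\eqref{eq:gap}. So $k$ is a cut of $\bn$, and $\bn=(\bn',\bn'')$ as in
Lemma~\ref{lm:chain}. For small $\epsilon$ and $\eta$, the function
$\Gamma(X)=G_k(x(1,X))$ is positive at $w$. We may thus write $u=\Gamma(2p)u'$.
Put
\[
\phi=(1\otimes\Omega_{\bn'}\otimes\Omega_{\bn''})u,\qquad
\phi'=(1\otimes\Omega_{\bn'}\otimes\Omega_{\bn''})u'.
\]
These vectors exist by the induction hypothesis. By Proposition~\ref{prop:W}~i),
\eqref{eq:free} and the remark following \eqref{eq:free}, we have
$\tilde W_{G_k}\phi'=\phi$. So $e^{\ri tH}J_ke^{-\ri t\tilde H_k}\phi$ converges, by
Proposition~\ref{prop:W}~iii). The induction hypothesis and Lemma~\ref{lm:chain}
give, up to a constant phase,
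\begin{equation}\label{eq:chain}
J_ke^{-\ri t\tilde H_k}(1\otimes\Omega_{\bn'}\otimes\Omega_{\bn''})u
-I_\bn e^{-\ri tH_\bn}u\to0\qquad\text{for all }u=P_\bn u .
\end{equation}
Hence $\Omega_\bn u$ exists.

The intertwining property follows from the existence of the limit, and
\eqref{eq:free} identifies the initial projection. In the state
$I_\bn e^{-\ri tH_\bn}u$, the ordered eigenvalues of $-\ri X_d/t$ have a limiting
distribution under which their multiplicities are $n_1,\dots,n_q$. For different
$\bn$ these distributions are mutually singular. So the ranges are orthogonal.

\medskip\noindent{\it Completeness.}
Let $\mathcal M=\bigoplus_\bn\Ran\Omega_\bn$. This is a closed subspace that
contains $\cH_N^{\rm pp}$. Let $\psi$ have energy at most $E$. By the induction
hypothesis, $W_k^+\psi$ is a finite sum of vectors
$(1\otimes\Omega_{\bn'}\otimes\Omega_{\bn''})u$. From \eqref{eq:split2} and
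\eqref{eq:chain} we get $W_{G_k}\psi\in\mathcal M$. Thus
$W(\epsilon,\eta)\psi\in\mathcal M$.

Now let $\phi\perp\mathcal M$, and take $\psi=1_{[0,E]}(H)\phi$. Then
$\psi\perp\cH_N^{\rm pp}$. Since $W$ commutes with $H$,
\[
\sprod{\psi}{W(\epsilon,\eta)\psi}=\sprod{\phi}{W(\epsilon,\eta)\psi}=0
\]
for all $\epsilon,\eta$. Theorem~\ref{thm:pos} gives $\psi=0$. As $E$ is arbitrary,
$\phi=0$. This proves \eqref{eq:AC}, and with it the unitarity of the scattering
matrix. For $\bn\neq(N)$, the operator $H_\bn$ is absolutely continuous on
$\Ran P_\bn$. Hence $H$ has no singular continuous spectrum.
\end{proof}

\appendix

\section{Locality and Commutators}\label{sec:loc}

The results of this appendix hold for $H$ and for $H_\bn$. They follow from (F1)
and (F2) by the method of \cite{CGT}. Let $g$ be smooth on $[0,\infty)$, with
$|g^{(m)}(\lambda)|\leq C_m(1+\lambda)^{-m}$ for all $m$. Then
$g(\lambda)=\int\hat g(\tau)\cos(\tau\sqrt\lambda)\,\rd\tau$, where the distribution
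$\hat g$ agrees with a Schwartz function outside any neighborhood of $0$. Fix an
even $\zeta\in C_0^\infty(-1,1)$ equal to $1$ near $0$. For $\ell\geq1$, put
\begin{equation}\label{eq:trunc}
g_\ell(\lambda)=\int\zeta(\tau/\ell)\,\hat g(\tau)\cos(\tau\sqrt\lambda)\,\rd\tau .
\end{equation}
Then $\sup_\lambda(1+\lambda)^m|g-g_\ell|\lesssim\ell^{-m}$ for every $m$, and
$g_\ell(H)$ enlarges supports by at most $\ell$. So, for gauge invariant sets
$S,S'$ and all $m$,
\begin{equation}\label{eq:ql}
\|1_S\,g(H)1_{S'}\|\lesssim(1+\operatorname{dist}(S,S'))^{-m}.
\end{equation}
Each constant is bounded by a multiple of a finite sum of the $C_m$.

\begin{lemma}\label{lm:comm}
Let $x=(x_1,\dots,x_n)$ be real, gauge invariant Lipschitz functions. All iterated
commutators of $g(H)$ with the $x_\nu$ satisfy \eqref{eq:ql}, with constants
proportional to the product of the Lipschitz constants involved. For smooth $f$
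with bounded derivatives, and some $n_0$ depending only on $n$,
\[
\Big\|[g(H),f(x)]-\sum_\nu[g(H),x_\nu]\,\partial_\nu f(x)\Big\|
\lesssim\max_{2\leq|\alpha|\leq n_0}\|\partial^\alpha f\|_\infty .
\]
Moreover,
$\|[[g(H),x_\nu],f(x)]\|\lesssim\max_{1\leq|\alpha|\leq n_0}\|\partial^\alpha f\|_\infty$.
\end{lemma}

\begin{proof}
Normalize the Lipschitz constants to $1$ and divide $\R^n$ into unit cubes
$\mathcal Q$. By \eqref{eq:ql}, the blocks $1(x\in\mathcal Q)\,g(H)\,1(x\in\mathcal Q')$
decay faster than any power of the distance between the cubes. Each operator in
the lemma is obtained by multiplying these blocks by a smooth function $w(x,x')$,
where $x$ acts on the left and $x'$ on the right. Here $w$ is a product of
differences, or a Taylor remainder of $f$. Extend $w$ from $\mathcal Q\times\mathcal Q'$
to a smooth periodic function and expand it in a Fourier series. This shows that
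the norm of a block grows by at most a $C^m$-norm of $w$ near
$\mathcal Q\times\mathcal Q'$, with $m$ depending only on $n$. That norm is at most
the asserted bound times a power of one plus the distance between the cubes.
Schur's test completes the proof.
\end{proof}

\section{Bounds on the Interaction}

In this appendix $\fl$ is the algebra of any $\bn$, including $\fl=\fg$. The
function $u\in C_0^\infty(\fl^d;\F(\fl))$ is supported in $|Z|\leq r/c$. It need not
be a singlet.

\begin{lemma}\label{lm:apriori}
We have $\|u\|_2\lesssim\|u\|+r^{-1}\|H_\fl u\|$ and
$\|u\|_n\lesssim\sum_{m\leq n}\|(H_\fl/r)^mu\|$.
\end{lemma}

\begin{proof}
Let $a_\alpha$ run through the components of $-\ri r^{-1/2}\nabla$ and of
$r^{-1/2}[Z_s,Z_{s'}]$, $s<s'$. Then $H_\fl/r=\sum_\alpha a_\alpha^2+H_F/r$. On
$|Z|\leq r/c$, the operator $H_F/r$ and all iterated commutators of the $a_\alpha$
with each other and with $H_F/r$ are bounded uniformly in $r$. So $\|u\|_n$ is
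equivalent to $\sum\|wu\|$, summed over the products $w$ of at most $n$ of the
$a_\alpha$. If $w$ has $n$ factors, commuting $H_\fl/r$ through $w$ gives
\[
\sum_\alpha\|a_\alpha wu\|^2=\operatorname{Re}\sprod{wu}{w(H_\fl/r)u}+O(\|u\|_n^2).
\]
The second bound follows by induction. For the first one, use this identity for
$n=0$ and $n=1$, and estimate the scalar product by
$\|w^*wu\|\,\|(H_\fl/r)u\|$.
\end{proof}

The last lemma is a special case of Melin's inequality \cite{Me}. We need it
because $H_\fl\geq0$ is known only on singlets, whereas excited off-diagonal modes
carry gauge charge.

\begin{lemma}\label{lm:melin}
For every $\epsilon>0$ there is an $\eta>0$ such that, for all large $r$,
\[
\sprod{u}{(H_\fl-\eta V)u}\geq-\epsilon r\|u\|^2 .
\]
\end{lemma}

\begin{proof}
Put $Z=r\xi$ and $\hbar=r^{-3}$. Then $r^{-1}(H_\fl-\eta V)$ becomes
\[
-\hbar\Delta_\xi+(1-\eta)\hbar^{-1}V(\xi)+H_F(\xi),\qquad|\xi|\leq1/c .
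\]
A fixed partition of unity produces errors $O(\hbar)$. So it suffices to prove the
lower bound $-C\eta$, for small $\hbar$, in some neighborhood of each point $\xi_0$,
with $C$ independent of $\xi_0$ and $\eta$. This is clear if $V(\xi_0)>0$.

If $V(\xi_0)=0$, the maps $\ad\xi_{0,s}$ commute. Put
$M_0=(-\sum_s(\ad\xi_{0,s})^2)^{1/2}$, acting on $\fl$. The nonzero eigenvalues
$\omega_j^2$ of the quadratic part of $V$ at $\xi_0$ are those of $M_0^2$, each
repeated $d-1$ times. Also $|K(\xi_0)|=M_0\otimes1$. Hence the lowest eigenvalue of
$H_F(\xi_0)$ is $-\sum_j\omega_j$.

By the Morse lemma with parameters, there are local coordinates $(w,w')$,
orthonormal at $\xi_0$, in which $V=\sum_j\omega_j^2w_j^2+V_1(w')$. Here $V_1\geq0$,
because $V\geq0$. In a small neighborhood, the metric and the volume element differ
from the Euclidean ones by factors $1+O(\eta)$, and $H_F-H_F(\xi_0)=O(\eta)$. The
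inequalities $-\hbar\partial_{w_j}^2+\hbar^{-1}\omega_j^2w_j^2\geq\omega_j$ now give
the lower bound $-C\eta$.
\end{proof}

\end{document}
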